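\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\nabla}
\newcommand{\ov}{\overline v}
\newcommand{\uv}{\underline v}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\title[The one-phase problem in Carnot groups]{The one-phase Bernoulli problem in Carnot groups: smoothness of the free boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the one-phase Bernoulli problem for the sub-Laplacian in a Carnot group of arbitrary step. We prove that flat free boundaries are $C^\infty$ non-characteristic hypersurfaces, and that the same holds for the degenerate one-phase problems of Alt--Phillips type. As an application, the free boundary of a minimizer of the Alt--Caffarelli functional is smooth outside a closed set of Hausdorff dimension strictly less than $Q-1$, where $Q$ is the homogeneous dimension. This set can be nonempty in the first Heisenberg group.
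\end{abstract}

\maketitle

\section{Introduction}

\subsection{The one-phase problem in Carnot groups}
Let $\G$ be a Carnot group with orthonormal horizontal frame $X_1,\dots,X_m$, $m\ge2$. We write $\D=(X_1,\dots,X_m)$ and $\Delta=\sum X_i^2$, and consider the functional
\begin{equation}\label{eq:J}
J(u,\Omega)=\int_\Omega\big(|\D u|^2+\chi_{\{u>0\}}\big).
\end{equation}
Its nonnegative minimizers formally solve the Bernoulli problem
\begin{equation}\label{eq:bern}
\Delta u=0\quad\text{in }\{u>0\},\qquad |\D u|=1\quad\text{on }\Gamma(u):=\Omega\cap\partial\{u>0\}.
\end{equation}

For $\G=\R^n$, Alt and Caffarelli \cite{AC} proved that flat free boundaries of minimizers are $C^{1,\alpha}$ and that the remaining points form an $\mathcal H^{n-1}$-null set. Higher regularity follows from the hodograph transform \cite{KN}. The singular set has codimension at least five \cite{We,JS}, and De Silva \cite{DeS} gave a proof of the flatness theorem for viscosity solutions.

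Much less is known in non-abelian groups. Ferrari and Valdinoci \cite{FV} obtained density estimates in the Heisenberg group. Ferrari, Forcillo and Merlino \cite{FFM} proved that almost minimizers are intrinsically Lipschitz in groups of step two. To our knowledge, the regularity of the free boundary has remained open, even for flat solutions in the first Heisenberg group. The closest results concern the obstacle problem, where intrinsic $C^{1,\alpha}$ regularity was proved in groups of step two \cite{DGP} and for the Kolmogorov operator \cite{Ny}.

Several Euclidean tools are missing. Horizontal derivatives do not commute with $\Delta$. The natural analogue of the Alt--Caffarelli--Friedman formula is not monotone \cite{FF}. The hodograph transform produces vector fields that depend on the unknown. Finally, a smooth hypersurface may have \emph{characteristic} points, at which every $X_i$ is tangent to it.

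Our purpose is to prove the Alt--Caffarelli theorem, with $C^\infty$ regularity, in every Carnot group. We work with a family of problems that contains \eqref{eq:bern}. Fix $s\ge0$ and set
\[
\cN(w):=\Delta w+\frac s2\,\frac{|\D w|^2-1}{w}.
\]

\begin{definition}\label{def:sol}
A continuous function $w\ge0$ is a \emph{solution} in $\Omega$ if the following hold.
\begin{enumerate}
\item $w$ is smooth and $\cN(w)=0$ in $\{w>0\}$.
\item Let $\phi$ be smooth near $p\in\Gamma(w)$, with $\phi(p)=0$ and $\D\phi(p)\ne0$. If $\phi^+\le w$ near $p$, then $|\D\phi(p)|\le1$. If $\phi^+\ge w$ near $p$, then $|\D\phi(p)|\ge1$.
\end{enumerate}
\end{definition}

The case $s=0$ is \eqref{eq:bern}. In general, with $\beta=1+s/2$, every smooth positive function $w$ satisfies
\begin{equation}\label{eq:power}
\Delta(w^\beta)=\beta(\beta-1)w^{\beta-2}+\beta w^{\beta-1}\cN(w).
\end{equation}
Thus for $s>0$ the function $u=w^\beta$ solves the Alt--Phillips equation $\Delta u=cu^{\gamma-1}$ with $\gamma=2-2/\beta\in(0,2)$. This formulation is due to De Silva and Savin \cite{DS21}. Smoothness of the regular free boundary in $\R^n$ was proved in \cite{RR}.

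\subsection{Degenerate equations and higher regularity}
Our method has two ideas in common with the work of Dong and Jeon \cite{DJ} on equations weighted by a power of the distance to the boundary.

The first is to run Campanato's iteration with comparison functions obtained by integrating the equation in the normal variable. Here this gives a finite-dimensional family of profiles $W_P$, one for each polynomial candidate $P$ for the free boundary. The iteration then yields expansions of every order, with no change of variables and no differentiation of the nonlinear problem.

The second idea, which goes back to \cite{TTV}, is that a quotient of two solutions solves a weighted conormal problem. In \cite{DJ} such a problem is treated by tangential differences, followed by an explicit integration in the normal variable, which we use as well. Here the quotient is the normalized error $(w-W_P)/\e$ in the limit $\e\to0$. It solves
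\begin{equation}\label{eq:lin}
\cL v:=t^{-s}\sum_{i=1}^mX_i(t^sX_iv)=\Delta v+\frac st\,\partial_tv=0\quad\text{in }\{t>0\},
\end{equation}
where $t$ is a horizontal coordinate. The half-space $\{t>0\}$ is invariant under a normal subgroup of codimension one, and this supplies the tangential differences.

We also borrow from other sources. The notion of flatness and the linearization by compactness are those of \cite{DeS,DS21}, which we combine with half-relaxed limits and doubling of variables \cite{CIL}. Higher regularity by pointwise approximation appears in \cite{DS15,LZ}, tangential differences for viscosity Neumann problems in \cite{MS}, and right-invariant derivatives in \cite{DGP}.

\subsection{Main results}
The notation is explained in Section~\ref{sec:not}. We call $p\in\Gamma(w)$ \emph{regular} if, near $p$, the set $\Gamma(w)$ is a $C^\infty$ non-characteristic hypersurface, $\{w>0\}$ is one of its two sides, and $w$ is $C^\infty$ up to it from that side. Smoothness is always meant in the ordinary Euclidean sense. The points of $\Gamma(w)$ that are not regular form a relatively closed set $\Sigma(w)$.

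\begin{theorem}\label{thm:flat}
There is $\e_0=\e_0(\G,s)\in(0,1/8)$ with the following property. Let $w$ be a solution in $B_1$ such that, for some unit vector $e\in\R^m$,
\[
(x\cdot e-\e_0)^+\le w\le(x\cdot e+\e_0)^+\quad\text{in }B_1.
\]
Then every point of $\Gamma(w)\cap B_{1/2}$ is regular.
\end{theorem}

For minimizers of \eqref{eq:J}, no flatness assumption is needed.

\begin{theorem}\label{thm:min}
Let $u\ge0$ be a minimizer of $J$ in an open set $\Omega\subset\G$. Then $u$ is locally Lipschitz with respect to $d$, the free boundary has locally finite $\mathcal H^{Q-1}$ measure, and
\[
\dim_{\mathcal H}\Sigma(u)\le Q-1-\e_1,
\]
where $\e_1>0$ depends only on $\G$. In particular, the regular points form an open dense subset of $\Gamma(u)$ of full $\mathcal H^{Q-1}$ measure.
\end{theorem}

We do not determine the best value of $\e_1$. However, $\Sigma(u)$ cannot be omitted. This is in contrast with $\R^n$, $n\le4$, where it is empty \cite{JS}.

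\begin{proposition}\label{prop:ex}
In the first Heisenberg group there is a minimizer $u$ of $J$ with $\Sigma(u)\neq\emptyset$.
\end{proposition}

\subsection{Notation and structure of the paper}\label{sec:not}
The Lie algebra of $\G$ is $V_1\oplus\dots\oplus V_\nu$, and $Q=\sum j\dim V_j$. We denote by $\delta_r$ the dilations and by $x=x(g)\in\R^m$ the first-layer coordinates of $g$. The balls $B_r(p)$, $B_r=B_r(0)$, and Hausdorff measures refer to the Carnot--Carath\'eodory distance $d$. Euclidean distances and derivatives are written $|g-p|$ and $D$. On bounded sets,
\begin{equation}\label{eq:dist}
c|g-p|\le d(g,p)\le C|g-p|^{1/\nu}.
\end{equation}
The rescaling $w_{p,r}(g):=r^{-1}w(p\,\delta_rg)$ preserves solutions and minimizers.

Given a unit vector $e$, we rotate the frame so that $X_1$ has direction $e$. Let $\mathfrak h$ be the ideal spanned by $X_2,\dots,X_m$ and $V_2,\dots,V_\nu$. We identify $H=\exp\mathfrak h$ with $\mathfrak h$, using a basis adapted to the layers. Each $g\in\G$ is uniquely $\xi\exp(tX_1)$ with $\xi\in H$ and $t=x\cdot e$. In the coordinates $(t,\xi)$,
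\[
X_1=\partial_t,\qquad X_i=Z_i(t):=e^{t\operatorname{ad}X_1}X_i\in\mathfrak h\quad(i\ge2),
\]
where $Z_i(t)$ acts on $\xi$ as a left-invariant vector field of $H$. Left translation by $h\in H$ is $(t,\xi)\mapsto(t,h\xi)$. We set
\[
\cC_r:=\delta_r\{|t|<1,\ |\xi|<1\},\qquad \cC_r^+:=\cC_r\cap\{t\ge0\}.
\]

The variable $t$ has weight $1$, and the coordinates in $V_j$ have weight $j$. Let $\cP_k$ be the space of polynomials in $\xi$ of weighted degree at most $k$. For $P\in\cP_k$, let $\|P\|$ be the sum of the absolute values of its coefficients, and put
\[
\rho_P:=t-P(\xi),\qquad P_r(\xi):=r^{-1}P(\delta_r\xi).
\]
We say that $w$ is \emph{$\e$-close to $W$} in a set if $(W-\e)^+\le w\le(W+\e)^+$ there.

Section~\ref{sec:prel} collects known facts and constructs the profiles. Section~\ref{sec:lin} treats the linear problem \eqref{eq:lin}. Theorem~\ref{thm:flat} is proved in Section~\ref{sec:HO}, and Theorem~\ref{thm:min} and Proposition~\ref{prop:ex} in Section~\ref{sec:min}.

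\section{Preliminary lemmas}\label{sec:prel}

We begin with standard subelliptic theory. Part (a) below follows from \cite[Theorem 6.1]{Fo} and a bootstrap. For (b) and (c), see \cite{Ho,CDG,Je}.

\begin{lemma}\label{lem:known}
Let $O'\Subset O\subset\G$ be open.
\begin{itemize}
\item[(a)] A family of functions $y$ with $y$ and $\Delta y$ uniformly bounded in $O$ is equicontinuous in $O'$. If $F$ is smooth on $[a,b]$, the continuous solutions $y:O\to[a,b]$ of $\Delta y=F(y)$ are smooth, with uniform bounds in each $C^j(O')$.
\item[(b)] Let $\omega$ be smooth and positive. Distributional solutions of $\sum X_i(\omega X_iy)=0$ in $O$ are smooth, and $\|y\|_{C^j(O')}\le C\|y\|_{L^1(O)}$. If $O$ is connected and $y\ge0$, then $\sup_{O'}y\le C\inf_{O'}y$.
\item[(c)] The Poincar\'e inequality holds in the balls $B_r$. Nonnegative weak subsolutions of $\Delta y=0$ satisfy the Caccioppoli inequality and $\sup_{B_{r/2}}y\le Cr^{-Q}\int_{B_r}y$.
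\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:bony}
Let $O$ be open and connected, and let $F$ be a nonempty, proper, relatively closed subset of $O$. Then some open Euclidean ball in $O\setminus F$ touches $F$ at a non-characteristic point of its boundary sphere.
\end{lemma}

\begin{proof}
Otherwise each $X_i$ is orthogonal to every exterior normal of $F$. By \cite[Th\'eor\`eme 2.1]{Bo}, integral curves of $X_i$ in $O$ that meet $F$ stay in $F$. Chow's theorem then gives $F=O$.
\end{proof}

We next use two facts from real analysis. The first is \cite[Lemma 5.6]{CC} and the second is Campanato's characterization \cite{Ca}.

\begin{lemma}\label{lem:real}
\begin{itemize}
\item[(a)] Let $f$ be bounded on an interval, and suppose that the functions $|\lambda|^{-b}(f(\cdot+\lambda)-f)$ are bounded in $C^\alpha$, where $\alpha,b\in(0,1)$. Then $f\in C^{\alpha+b}$ if $\alpha+b<1$, and $f\in C^{0,1}$ if $\alpha+b>1$, with the corresponding estimates.
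\item[(b)] Let $f$ be bounded in a Euclidean ball. Suppose that for each $\xi$ there is a polynomial $f_\xi$ of degree at most $l$ with $|f(\xi')-f_\xi(\xi')|\le C|\xi'-\xi|^{l+1}$, where $C$ is independent of $\xi$ and $\xi'$. Then $f\in C^{l,1}_{\rm loc}$.
\end{itemize}
\end{lemma}

The last lemma of this section constructs the comparison functions.

\begin{lemma}\label{lem:profile}
Fix $k\ge1$. For each $q\in\cP_k$ there is a unique polynomial $T_q$ with
\[
\cL T_q=0,\qquad T_q(0,\cdot)=-q,\qquad \partial_tT_q(0,\cdot)=0.
\]
Moreover, there are functions $W_P(g)$, smooth in $(P,g)\in\cP_k\times\G$, with the following properties.
\begin{itemize}
\item[(a)] $W_0=t$, $W_{P_r}(g)=r^{-1}W_P(\delta_rg)$, and $\frac{d}{d\lambda}W_{\lambda q}\big|_{\lambda=0}=T_q$.
\item[(b)] If $\|P\|$ is small, then in $\cC_2$ we have $\frac12\le W_P/\rho_P\le2$ and $\partial_tW_P\ge\frac12$. The function $G_P:=(|\D W_P|^2-1)/W_P$ is smooth there, and
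\begin{equation}\label{eq:error}
|G_P|\le C\|P\|,\qquad |\cN(W_P)|\le C\|P\|^2|\rho_P|^{k-1}.
\end{equation}
\item[(c)] If $k=1$ and $P(0)=0$, then $W_P=x\cdot e'$ for a unit vector $e'$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\sum_{i\ge2}Z_i(t)^2=\sum_{l\ge0}t^lM_l$. By homogeneity, the operator $M_l$ acts on $\xi$ and lowers weighted degrees by $l+2$. For $T=\sum b_j(\xi)t^j$ with $b_0=-q$ and $b_1=0$, the equation $\cL T=0$ reads
\begin{equation}\label{eq:rec}
j(j-1+s)\,b_j=-\sum_{l=0}^{j-2}M_lb_{j-2-l},\qquad j\ge2.
\end{equation}
This determines $b_j$, which has weighted degree at most $k-j$. In particular $b_j=0$ for $j>k$, and the first assertion follows.

Now use $(\rho,\xi)$ as coordinates, where $\rho=\rho_P$. Let $A(\xi)\ge1$ be the value of $|\D\rho|^2=1+\sum_{i\ge2}(Z_i(t)P)^2$ at $\rho=0$. We look for
\[
W_P=\sum_{j=1}^kc_j(\xi)\rho^j,\qquad c_1=A^{-1/2}.
\]
Then $|\D W_P|=1$ on $\{\rho=0\}$, so $G_P$ and $\cN(W_P)$ are smooth across this hypersurface. For $2\le j\le k$, the coefficient of $\rho^{j-2}$ in the Taylor expansion of $\cN(W_P)$ is
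\[
j(j-1+s)A\,c_j+\big(\text{an expression in $P$, $c_1,\dots,c_{j-1}$ and their derivatives}\big).
\]
Hence there is exactly one choice of $c_2,\dots,c_k$ for which $\cN(W_P)=O(\rho^{k-1})$, and it depends smoothly on $P$. Uniqueness gives $W_0=t$ and the scaling identity. If $k=1$ and $P(0)=0$, then $P$ is linear in $x_2,\dots,x_m$ and $A$ is constant, which gives (c).

For small $P$, the function $W_P/\rho$ is close to $1$ in $\cC_2$. Thus $G_P$ and $E_P:=\rho^{1-k}\cN(W_P)$ are smooth in $(P,g)$ there, and they vanish for $P=0$. This proves (b), except for the power $2$ in \eqref{eq:error}.

Let a dot denote the derivative at $P=0$ in the direction $q$, and let $V=\dot W$. Since $\dot\rho=-q$ and $\dot c_1=0$, we have $V=-q+\sum_{j=2}^k\dot c_jt^j$. Differentiating $\cN(W_P)=\rho^{k-1}E_P$ gives $\cL V=t^{k-1}\dot E$. So the coefficients of $V$ satisfy \eqref{eq:rec} for $j\le k$, and $V=T_q$. Consequently $\dot E=0$, and $|E_P|\le C\|P\|^2$.
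\end{proof}

\section{Schauder type estimates for the linearized problem}\label{sec:lin}

Here we prove boundary regularity for \eqref{eq:lin} with a conormal condition. The condition is imposed on two semicontinuous functions, since this is the form in which it arises.

\begin{definition}\label{def:pair}
Let $O$ be relatively open in $\{t\ge0\}$. Let $\uv\le\ov$ be bounded in $O$, with $\uv$ lower and $\ov$ upper semicontinuous. They form a \emph{solution pair} if the following hold.
\begin{enumerate}
\item In $O\cap\{t>0\}$ both coincide with one smooth solution of $\cL v=0$.
\item Let $\phi$ be smooth and $p\in O\cap\{t=0\}$. If $\uv-\phi$ has a local minimum at $p$, then $\partial_t\phi(p)\le0$. If $\ov-\phi$ has a local maximum at $p$, then $\partial_t\phi(p)\ge0$.
\end{enumerate}
We write $v\in\cS(O)$ if $(v,v)$ is a solution pair.
\end{definition}

\begin{theorem}\label{thm:lin}
Let $(\uv,\ov)$ be a solution pair in $\cC_1^+$ with values in $[-1,1]$. Then $\uv=\ov=:v$ is smooth in $\cC_1^+$, $\partial_tv(0,\cdot)=0$, and $\|v\|_{C^j(\cC^+_{1/2})}\le C_j$ for every $j$.
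\end{theorem}

Solution pairs are preserved by dilations, by left translations in $H$, and by affine changes of the values. A negative factor exchanges the two functions.

We shall use the following normalization of test functions. Suppose that $\uv-\phi$ has a local minimum at $p=(0,\xi_0)$ and that $0<\eta<\partial_t\phi(p)$. For every $K>0$, the minimum persists and becomes strict if $\phi$ is replaced by
\begin{equation}\label{eq:test}
\phi(0,\xi)-|\xi-\xi_0|^2+\eta t+Kt^2.
\end{equation}
For large $K$, this function satisfies $\Delta\phi\ge2$ and $\partial_t\phi\ge\eta/2$ in a full neighborhood of $p$. In particular $\cL\phi>0$ there when $t>0$. It follows that $\cS(O)$ is closed under uniform limits: the minimum points of the approximating functions could lie neither on $\{t=0\}$ nor in $\{t>0\}$.

\begin{lemma}\label{lem:holder}
There is $\alpha\in(0,1)$ such that every solution pair in $O$ satisfies $\uv=\ov=:v$ and
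\[
\|v\|_{C^\alpha(O')}\le C(O',O)\|v\|_{L^\infty(O)}\qquad\text{for compact }O'\subset O.
\]
\end{lemma}

\begin{proof}
Suppose first that $0\le\uv\le\ov\le1$ in $\cC_1^+$. Set
\[
\psi=\tfrac18-|\xi|^2+t+Kt^2,
\]
with $K$ so large that $\cL\psi>0$ in $\cC_1\cap\{t>0\}$. Choose $\kappa>0$ with $\kappa+K\kappa^2\le1/8$. Passing to the pair $(1-\ov,1-\uv)$ if necessary, we may assume $\uv(\kappa,0)\ge1/2$. By Lemma~\ref{lem:known}(b), $\uv\ge c>0$ on $\{t=\kappa,\ |\xi|\le1/2\}$.

Consider $\uv-c\psi$ on $\{0\le t\le\kappa,\ |\xi|\le1/2\}$. It is nonnegative where $t=\kappa$ or $|\xi|=1/2$. It has no interior minimum because $\cL\psi>0$. It has no minimum at the remaining points of $\{t=0\}$ because $\partial_t\psi>0$. Hence $\uv\ge c\psi$, and so $\uv\ge c/16$ in a fixed neighborhood of the origin.

Now take a pair in $O$ with values in $[-1,1]$. Iterating the last estimate, we get
\[
\sup_{\xi\cC_r^+}\ov-\inf_{\xi\cC_r^+}\uv\le Cr^{\alpha_0}
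\]
for some $\alpha_0>0$, locally uniformly in the boundary point $(0,\xi)$. Thus $\uv=\ov$. Also, Lemma~\ref{lem:known}(b) and scaling give $|Dv|\le Ct^{-\nu}$ locally.

Let $g=(t,\xi)$ and $g'$ be nearby points, and put $r=|g-g'|^{1/(2\nu)}$. If $t\ge r$, the gradient bound gives $|v(g)-v(g')|\le C|g-g'|^{1/2}$. If $t<r$, both points lie in $\xi\cC^+_{Cr}$, and $|v(g)-v(g')|\le Cr^{\alpha_0}$.
\end{proof}

\begin{lemma}\label{lem:linear}
$\cS(O)$ is a vector space.
\end{lemma}

\begin{proof}
Let $v_1,v_2\in\cS(O)$. By symmetry, it suffices to exclude that $v_1-v_2-\phi$ has a local maximum at a boundary point $p$ with $\partial_t\phi(p)<0$. Suppose that it does. As in \eqref{eq:test}, there are $\eta>0$ and a smooth $\phi_0(\xi)$ such that, for every $K>0$,
\[
v_1-v_2-\phi_0(\xi)+2\eta t+Kt^2
\]
has a strict local maximum at $p$. Fix $K$ with $\sum_{i\ge2}Z_i(t)^2\phi_0\le K$ near $p$. For small $\sigma>0$, maximize
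\[
v_1(t,\xi)-v_2(t',\xi')-\phi_0(\xi)+\eta(t+t')+Kt^2-\sigma^{-1}|\xi(\xi')^{-1}|^2-\sigma^{-4}(t-t')^2
\]
over a small compact neighborhood of $(p,p)$ in $O\times O$. As $\sigma\to0$, the maximum points tend to $(p,p)$, and they satisfy $|t-t'|\le C\sigma^2$.

If $t=0$, then $v_1$ is touched from above by a function with normal derivative $-\eta-2\sigma^{-4}t'<0$. If $t'=0$, then $v_2$ is touched from below by a function with normal derivative $\eta+2\sigma^{-4}t>0$. Both cases are impossible, so $t,t'>0$.

Below, $v_1$ is evaluated at $(t,\xi)$ and $v_2$ at $(t',\xi')$. With $b=2\sigma^{-4}(t-t')$, the first-order conditions give $\partial_tv_1\le b\le\partial_tv_2$. Therefore
\[
\frac{\partial_tv_1}{t}-\frac{\partial_tv_2}{t'}\le b\Big(\frac1t-\frac1{t'}\Big)\le0.
\]
Moving $t$ and $t'$ by the same amount gives $\partial_t^2v_1-\partial_t^2v_2\le-2K$.

Next, move $\xi$ to $\xi e^{\lambda Z_i(t)}$ and $\xi'$ to $\xi'e^{\lambda Z_i(t')}$. The function
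\[
\big|\xi e^{\lambda Z_i(t)}e^{-\lambda Z_i(t')}(\xi')^{-1}\big|^2
\]
is smooth in all variables and is independent of $\lambda$ when $t=t'$. Its second derivative in $\lambda$ is thus $O(|t-t'|)$, and
\[
Z_i(t)^2v_1-Z_i(t')^2v_2\le Z_i(t)^2\phi_0+C\sigma^{-1}|t-t'|.
\]
Adding these inequalities, we obtain $0=\cL v_1-\cL v_2\le-K+C\sigma$. This is false for small $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
By Lemma~\ref{lem:holder}, $\uv=\ov=v\in\cS(\cC_1^+)$. We may decrease $\alpha$ so that it is irrational. All bounds below are local in $\cC_1^+$ and independent of $v$.

\step{1} We estimate the tangential derivatives. For $Z\in\mathfrak h$, let $v^\lambda(t,\xi)=v(t,e^{\lambda Z}\xi)$. By Lemmas~\ref{lem:holder} and~\ref{lem:linear}, the functions $|\lambda|^{-\alpha}(v^\lambda-v)$ belong to $\cS$ and are bounded. Hence they are bounded in $C^\alpha$. We apply Lemma~\ref{lem:real}(a) along the curves $\lambda\mapsto e^{\lambda Z}\xi$ and repeat the argument. After finitely many repetitions, the quotients $(v^\lambda-v)/\lambda$ are bounded.

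These quotients are then bounded in $C^\alpha$, so they converge locally uniformly to an element of $\cS$. The limit is the derivative of $v$ along the right-invariant field of $H$ generated by $Z$. We can now repeat the argument for this derivative. Since right-invariant fields span the tangent spaces of $H$, all derivatives $D_\xi^jv$ are continuous and bounded up to $t=0$.

\step{2} We integrate in the normal variable. Let $F=\sum_{i\ge2}Z_i(t)^2v$. The equation reads $\partial_t(t^s\partial_tv)=-t^sF$, so
\[
\partial_tv=b(\xi)\,t^{-s}-t\int_0^1\tau^sF(\tau t,\xi)\,d\tau
\]
for a continuous function $b$. If $s\ge1$, then $b=0$ because $v$ is bounded. If $s<1$, then
\[
v(t,\xi)=v(0,\xi)+\frac{b(\xi)}{1-s}\,t^{1-s}+O(t^2).
\]
If $b(\xi_0)>0$, the smooth function $v(0,\xi)+\eta t$ touches $v$ from below at $(0,\xi_0)$ for small $\eta>0$. This is forbidden, and $b(\xi_0)<0$ is excluded in the same way. Thus in all cases
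\[
\partial_tv=-t\int_0^1\tau^sF(\tau t,\xi)\,d\tau.
\]
Suppose that $\partial_t^iD^j_\xi v$ is bounded for all $i\le I$ and all $j$. Then the same holds for $F$, and the last formula gives the bounds for $i=I+1$. Induction on $I$ finishes the proof.
\end{proof}

\section{Higher order estimates for the free boundary}\label{sec:HO}

We first obtain an expansion of any order at one free boundary point, and then deduce Theorem~\ref{thm:flat}.

\subsection{Pointwise expansions}
In this subsection $e$ and $k\ge1$ are fixed, and constants may depend on $\G$, $s$, $e$ and $k$.

\begin{theorem}\label{thm:exp}
There are $\bar\e,C>0$ with the following property. Let $w$ be a solution in $\cC_1$ with $0\in\Gamma(w)$, and let $w$ be $\e$-close to $t$ in $\cC_1$, where $0<\e\le\bar\e$. Then there is $P\in\cP_k$, with $P(0)=0$ and $\|P\|\le C\e$, such that
\[
w\text{ is $C\e r^{k+1/2}$-close to $W_P$ in }\cC_r\qquad\text{for all }0<r\le1.
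\]
\end{theorem}

The main step is the following decay estimate.

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,1/4)$ and $C_0,\sigma_0>0$ with the following property. Let $w$ be a solution that is $\e$-close to $W_P$ in $\cC_1$, where
\[
0<\e\le\sigma_0,\qquad\|P\|\le\sigma_0,\qquad|\cN(W_P)|\le\sigma_0\e\quad\text{in }\cC_1.
\]
Then $w$ is $\e\theta^{k+1/2}$-close to $W_{P+\e q}$ in $\cC_\theta$ for some $q\in\cP_k$ with $\|q\|\le C_0$.
\end{lemma}

\begin{proof}
Let $v$ be as in Theorem~\ref{thm:lin}, and let $T$ be its Taylor polynomial at $0$ of weighted degree $k$. Since $t\cL$ is homogeneous and has polynomial coefficients, $\cL T=0$. Also $\partial_tT(0,\cdot)=0$. Hence $T=T_q$ for some $q\in\cP_k$, and
\begin{equation}\label{eq:taylor}
\|q\|\le C_0,\qquad|v-T_q|\le C_1r^{k+1}\quad\text{in }\overline{\cC_r^+}\text{ for }r\le1/4,
\end{equation}
with constants independent of $v$. Fix $\theta$ with $C_1\theta^{1/2}\le1/2$.

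Suppose that the lemma fails for $\sigma_0=1/j$, with data $w_j$, $P_j$, $\e_j$. Write $W_j=W_{P_j}$ and $G_j=G_{P_j}$. Then $W_j\to t$ smoothly, while $G_j\to0$ and $\cN(W_j)/\e_j\to0$ uniformly. Let $F_j$ be the closure of $\{w_j>0\}$ in $\cC_1$, and set
\[
v_j:=\frac{w_j-W_j}{\e_j}\quad\text{on }F_j.
\]
We have $|v_j|\le1$ and $\{W_j>\e_j\}\subset\{w_j>0\}\subset F_j\subset\{W_j\ge-\e_j\}$.

\step{1} We identify the interior equation. Let $y_j=(w_j^\beta-W_j^\beta)/\e_j$. On compact subsets of $\cC_1\cap\{t>0\}$, identity \eqref{eq:power} gives
\[
y_j=\beta t^{\beta-1}v_j+o(1),\qquad\Delta y_j=\beta(\beta-1)(\beta-2)t^{\beta-3}v_j+o(1).
\]
By Lemma~\ref{lem:known}(a), a subsequence of $v_j$ converges there locally uniformly to a function $v$. Both $t^{\beta-1}v$ and $t^{\beta-1}$ solve $\Delta y=(\beta-1)(\beta-2)t^{-2}y$. Their quotient $v$ therefore solves $\cL v=0$, and it is smooth for $t>0$.

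Along this subsequence, define for $g\in\cC_1^+$
\[
\uv(g):=\lim_{r\to0}\,\inf\{v_j(g'):\ j\ge1/r,\ g'\in F_j,\ |g'-g|<r\},
\]
and define $\ov$ in the same way with the supremum. These functions are lower and upper semicontinuous, respectively, and they equal $v$ for $t>0$.

\step{2} We show that $(\uv,\ov)$ is a solution pair. Suppose that $\uv-\phi$ has a local minimum at a boundary point $p=(0,\xi_0)$ with $\partial_t\phi(p)>0$. By \eqref{eq:test}, we may assume that the minimum is strict in a small cylinder $R=\{|t|\le a,\ |\xi-\xi_0|\le a\}$ in which $\Delta\phi\ge2$ and $\partial_t\phi\ge\eta/2$. Along a subsequence, $v_j-\phi$ attains its minimum $m_j$ over $F_j\cap R$ at points $p_j\to p$, and the numbers $m_j$ are bounded. Set
\[
\Phi_j:=W_j+\e_j(\phi+m_j).
\]
Then $\Phi_j\le w_j$ on $F_j\cap R$, with equality at $p_j$.

In fact $\Phi_j^+\le w_j$ in all of $R$ for large $j$. Indeed, $\partial_t\Phi_j>0$ in $R$, and $w_j>0$ on the top of $R$. Starting at a zero of $w_j$ and increasing $t$, we reach a point of $\Gamma(w_j)$, where $\Phi_j\le0$. Hence $\Phi_j\le0$ at the starting point.

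From $|\D W_j|^2-1=G_jW_j$ we get
\[
|\D\Phi_j|^2-1=G_j\Phi_j+\e_jS_j,\qquad S_j:=2\D W_j\cdot\D\phi-G_j(\phi+m_j)+\e_j|\D\phi|^2.
\]
Since $S_j\to2\partial_t\phi$ uniformly, $S_j>0$ for large $j$. If $p_j\in\Gamma(w_j)$, then $|\D\Phi_j(p_j)|>1$, which contradicts Definition~\ref{def:sol}. If $w_j(p_j)>0$, then at $p_j$
\[
0=\cN(w_j)\ge\cN(\Phi_j)=\cN(W_j)+\e_j\Delta\phi+\frac{s\,\e_jS_j}{2\Phi_j}>0,
\]
which is again a contradiction.

The condition for $\ov$ is proved by reversing the inequalities. In that case $w_j\le\Phi_j$ on $F_j\cap R$ gives $w_j\le\Phi_j^+$ in $R$ directly.

\step{3} By Theorem~\ref{thm:lin}, $\uv=\ov=v$, and \eqref{eq:taylor} holds for some $q$. Hence
\[
\limsup_{j\to\infty}\ \sup_{F_j\cap\overline{\cC_\theta}}|v_j-T_q|\le\tfrac12\theta^{k+1/2}.
\]
Let $W_j'=W_{P_j+\e_jq}$. Since $W_P$ is smooth in $P$ and $P_j\to0$, Lemma~\ref{lem:profile}(a) gives $(W'_j-W_j)/\e_j\to T_q$ uniformly. Thus, for large $j$,
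\[
|w_j-W_j'|\le\e_j\theta^{k+1/2}\quad\text{on }F_j\cap\overline{\cC_\theta}.
\]
Moving in the $t$ direction as in Step 2, we also find $W_j'\le\e_j\theta^{k+1/2}$ at the zeros of $w_j$ in $\cC_\theta$. So $w_j$ satisfies the conclusion of the lemma, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Let $r_j=\theta^j$ and $C_*=C_0/(1-\theta^{1/2})$. Starting from $P^0=0$, we construct $P^j\in\cP_k$ such that
\begin{equation}\label{eq:ind}
w\text{ is $\e r_j^{k+1/2}$-close to $W_{P^j}$ in }\cC_{r_j},
\end{equation}
and
\begin{equation}\label{eq:incr}
P^{j+1}(\xi)=P^j(\xi)+\e r_j^{k+1/2}q^j(\delta_{1/r_j}\xi),\qquad\|q^j\|\le C_0.
\end{equation}

Suppose that $P^0,\dots,P^j$ have been found. By \eqref{eq:incr}, $\|P^j\|\le C_*\e$. Since $0\in\Gamma(w)$, \eqref{eq:ind} gives $|W_{P^j}(0)|\le\e r_j^{k+1/2}$, and therefore $|P^j(0)|\le2\e r_j^{k+1/2}$. Rescaling does not increase the other coefficients. Hence $\hat P:=(P^j)_{r_j}$ satisfies $\|\hat P\|\le(C_*+2)\e$.

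The solution $w_{0,r_j}$ is $\e_j$-close to $W_{\hat P}$ in $\cC_1$, where $\e_j=\e r_j^{k-1/2}$. For $g\in\cC_1$, scaling and \eqref{eq:error} give
\[
|\cN(W_{\hat P})(g)|=r_j\,|\cN(W_{P^j})(\delta_{r_j}g)|\le C\|P^j\|^2r_j^k\,|\rho_{\hat P}(g)|^{k-1}\le C\e\,\e_j.
\]
If $\bar\e$ is small, Lemma~\ref{lem:decay} applies and yields $q^j$. This completes the induction.

By \eqref{eq:incr}, $P^j$ converges to some $P$ with $\|P\|\le C_*\e$ and $P(0)=0$. Moreover,
\[
\|(P-P^j)_{r_j}\|\le C_0\,\e\,r_j^{k-1}\sum_{i\ge j}r_i^{1/2}=C_*\e_j.
\]
Since $W_P$ is locally Lipschitz in $P$, scaling gives $|W_P-W_{P^j}|\le C\e r_j^{k+1/2}$ in $\cC_{r_j}$. Together with \eqref{eq:ind}, this proves the theorem.
\end{proof}

\subsection{Smoothness of the free boundary}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
We divide the argument into three steps.

\step{1} We first choose $\e_0$. Fix $e$, and suppose that $w$ is $\e$-close to $x\cdot e$ in $B_1$. Choose $r_0$ with $\cC_{r_0}\subset B_{1/2}$. If $p\in\Gamma(w)\cap B_{1/2}$, then $|t(p)|\le\e$, so $w_{p,r_0}$ is $(2\e/r_0)$-close to $t$ in $\cC_1$. For $\e\le\e(e)$ we apply Theorem~\ref{thm:exp} with $k=1$. By Lemma~\ref{lem:profile}(c), there is a unit vector $e_p$ such that
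\begin{equation}\label{eq:asflat}
w_{p,r}\text{ is $Cr^{1/2}$-close to $x\cdot e_p$ in $B_1$ for all small }r.
\end{equation}
A function that is $\e$-close to $x\cdot e'$ in $B_1$ is $(\e+|e-e'|)$-close to $x\cdot e$. By compactness of the sphere, one value $\e_0$ therefore gives \eqref{eq:asflat} for all directions $e$.

\step{2} Fix $p_0\in\Gamma(w)\cap B_{1/2}$ and $l\ge1$, and let $k=2\nu(l+1)$. Use the coordinates $(t,\xi)$ associated with $e_{p_0}$. By \eqref{eq:asflat}, after a rescaling we may assume that $p_0=0$ and that $w$ is $\e$-close to $t$ in $\cC_2$, with $\e$ as small as we wish.

Theorem~\ref{thm:exp} then applies to $w(p\,\cdot)$ for every $p\in\Gamma(w)$ near $0$, and gives a polynomial $P^p$. Put $\cW_p(g)=W_{P^p}(p^{-1}g)$. In a fixed neighborhood of $0$, these functions have uniformly bounded derivatives of each order, $\cW_p(p)=0$, and $\partial_t\cW_p\ge1/2$. By \eqref{eq:dist},
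\begin{equation}\label{eq:eucl}
\big(\cW_p(g)-C|g-p|^{l+1}\big)^+\le w(g)\le\big(\cW_p(g)+C|g-p|^{l+1}\big)^+.
\end{equation}
In particular, $|\cW_p(p')|\le C|p-p'|^{l+1}$ for $p=(t,\xi)$ and $p'=(t',\xi')$ in $\Gamma(w)$. It follows that
\[
|t-t'|\le C|\xi-\xi'|+C|p-p'|^2,
\]
and so $|t-t'|\le C|\xi-\xi'|$ in a smaller neighborhood.

By \eqref{eq:eucl} with $p=0$, for small $a>0$ and $|\xi|$ much smaller than $a$, we have $w(a,\xi)>0=w(-a,\xi)$. Thus, near $0$, $\Gamma(w)$ is a Lipschitz graph $\{t=f(\xi)\}$ and $\{w>0\}=\{t>f(\xi)\}$.

The zero set of $\cW_p$ is a graph $\{t=f_p(\xi)\}$ with uniform $C^{l+1}$ bounds, and
\[
|f(\xi')-f_p(\xi')|\le2|\cW_p(p')|\le C|\xi'-\xi|^{l+1}.
\]
Lemma~\ref{lem:real}(b) gives $f\in C^{l,1}$. The graph is non-characteristic because $X_1=\partial_t$ is transversal to it.

\step{3} It remains to bound the derivatives of $w$. Let $g=(f(\xi)+r,\xi)$ with $r>0$ and $\xi$ small, and let $p=(f(\xi),\xi)$. Then $g=p\,\delta_r(1,0)$. In a fixed neighborhood of $(1,0)$, the functions $w_{p,r}$ and $W_{(P^p)_r}$ lie between two positive constants and differ by at most $Cr^{k-1/2}$.

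Both functions are bounded in $C^{2(l+1)}$ in a smaller neighborhood. For $w_{p,r}$ this follows from \eqref{eq:power} and Lemma~\ref{lem:known}(a). By interpolation, their difference is $O(r^{k/2-1/4})$ in $C^{l+1}$. Scaling back, we obtain for $j\le l+1$
\[
|D^j(w-\cW_p)(g)|\le Cr^{1-\nu j+k/2-1/4}\le C.
\]
Hence $w$ is $C^{l,1}$ up to $\Gamma(w)$ near $p_0$. Since $p_0$ and $l$ are arbitrary, the theorem follows.
\end{proof}

\section{Partial regularity for minimizers}\label{sec:min}

From now on $s=0$. Let $S^{1,2}$ denote the horizontal Sobolev space. A \emph{minimizer} in $\Omega$ is a nonnegative $u\in S^{1,2}_{\rm loc}(\Omega)$ such that $J(u,O)\le J(v,O)$ whenever $O\Subset\Omega$ and $v-u\in S^{1,2}_0(O)$. ``Harmonic'' refers to $\Delta$.

\subsection{Basic estimates}
The next three lemmas are the counterparts of results in \cite{AC}; see \cite{FV,FFM} for related statements in step two. We include proofs because we need them in every step.

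\begin{lemma}\label{lem:basic}
A minimizer $u$ is continuous, and it is harmonic in $\{u>0\}$. The distribution $\mu:=\Delta u$ is a nonnegative measure supported on $\Gamma(u)$. If $B_{8r}(p)\subset\Omega$, the following hold with constants depending only on $\G$.
\begin{itemize}
\item[(a)] If $u(p)=0$, then $u\le Cr$ and $|\D u|\le C$ in $B_r(p)$.
\item[(b)] There is $c_0\in(0,1)$ such that $u\le c_0r$ in $B_r(p)$ implies $u=0$ in $B_{r/2}(p)$.
\item[(c)] If $p\in\Gamma(u)$, then
\[
|\{u=0\}\cap B_r(p)|\ge cr^Q,\qquad cr^{Q-1}\le\mu(B_r(p))\le Cr^{Q-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Comparing $u$ with $u-\lambda\phi$, where $\phi\ge0$ and $\lambda\downarrow0$, gives $\mu\ge0$. If $h$ is the harmonic replacement of $u$ in a ball $B$, then $h\ge u$ and
\begin{equation}\label{eq:repl}
\int_B|\D(u-h)|^2\le|\{u=0\}\cap B|.
\end{equation}
By Lemma~\ref{lem:known}(b) and (c), for concentric balls with $\varrho<r$ we deduce
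\[
\int_{B_\varrho}|\D u|^2\le C(\varrho/r)^Q\int_{B_r}|\D u|^2+Cr^Q.
\]
The usual iteration and the Poincar\'e and Caccioppoli inequalities show that $u$ is $\frac12$-H\"older with respect to $d$. For a minimizer in $B_2$, the seminorm in $B_{1/4}$ is at most $C(1+\sup_{B_1}u)$. In particular $\{u>0\}$ is open, and $u$ is harmonic there. For the rest of the proof we take $p=0$ and $r=1$.

(a) Let $h$ be the replacement in $B_2$. By Harnack's inequality, $ch(0)\le h\le Ch(0)$ in $B_1$. Since $u(0)=0$, the H\"older estimate gives $u\le C\varrho^{1/2}(1+h(0))$ in $B_\varrho$. For a small fixed $\varrho$, this yields $h-u\ge\frac c2h(0)-C$ in $B_\varrho$. On the other hand, $\|h-u\|_{L^2}\le C$ by \eqref{eq:repl}. Hence $h(0)\le C$, and $u\le C$ in $B_1$.

Now let $g\in B_1$ be at distance $\varrho>0$ from $\{u=0\}$. The bound just proved, applied at a nearest zero, gives $u\le C\varrho$ in $B_\varrho(g)$. The interior estimate then gives $|\D u(g)|\le C$.

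(b) Let $a=\sup_{B_1}u$. Compare $u$ with $\zeta u$, where $\zeta=0$ in $B_{1/2}$ and $\zeta=1$ outside $B_{3/4}$. With the Caccioppoli inequality, this gives $|\{u>0\}\cap B_{1/2}|\le Ca^2$. Therefore
\[
\sup_{B_{1/4}}u\le C\int_{B_{1/2}}u\le Ca^3\le a/4
\]
if $a$ is small. Iterating, we get $u(0)=0$. The same argument applies at every point of $B_{1/2}$.

(c) Let $h$ be the replacement in $B_1$. By (b) and Harnack's inequality, $h\ge c$ in $B_{1/2}$. By (a), $u\le C\varrho$ in $B_\varrho$. Hence $\|h-u\|_{L^2}\ge c$, and \eqref{eq:repl} gives the first bound.

The upper bound for $\mu$ follows from (a) and $\int\phi\,d\mu=\int u\Delta\phi$, with $\phi$ a cutoff function. If the lower bound failed, a sequence of minimizers would converge in $B_1$ to a nonnegative harmonic function vanishing at $0$. This limit is identically zero, which contradicts (b).
\end{proof}

\begin{lemma}\label{lem:visc}
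Minimizers are solutions in the sense of Definition~\ref{def:sol}.
\end{lemma}

\begin{proof}
Suppose that $\phi^+$ touches $u$ from below at $p\in\Gamma(u)$ and that $|\D\phi(p)|>1$. Set
\[
\psi=(1-\eta)\phi+K\phi^2-|g-p|^2+\sigma.
\]
Choose $\eta$ small, then $K$ large, and then a small Euclidean ball around $p$. In this ball $\Delta\psi>0$, $|\D\psi|>1$, and $\psi\le u-|g-p|^2+\sigma$. For small $\sigma>0$, the function $\zeta=(\psi-u)^+$ is nonzero and compactly supported in the ball. Since $\D\zeta=\D\psi$ a.e.\ in $\{\zeta>0,\ u=0\}$,
\[
J(u+\zeta)-J(u)=\int\big(2\D\psi\cdot\D\zeta-|\D\zeta|^2\big)+|\{\zeta>0,\ u=0\}|\le-2\int\zeta\Delta\psi<0.
\]
This contradicts minimality.

Suppose next that $\phi^+$ touches $u$ from above and that $0<|\D\phi(p)|<1$. Set
\[
\psi=(1+\eta)\phi-K\phi^2+|g-p|^2-\sigma.
\]
As before, we can arrange that $\Delta\psi<0$ and $|\D\psi|<1$ in a small ball, and that $\zeta=(u-\psi^+)^+$ is compactly supported there. It is nonzero because $\psi(p)<0$ and $p\in\Gamma(u)$. With $E=\{\zeta>0,\ \psi\le0\}$,
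\begin{align*}
J(u)-J(u-\zeta)&=\int\big(|\D\zeta|^2+2\D\psi^+\cdot\D\zeta\big)+|E|\\
&\ge-2\int\zeta\Delta\psi+\int_E\big(|\D\zeta|^2-2\D\psi\cdot\D\zeta+1\big)>0.
\end{align*}
This is again a contradiction.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u_j$ be minimizers with locally uniformly bounded horizontal gradients, converging locally uniformly to $u$. Then $u$ is a minimizer, and interior limits of points of $\Gamma(u_j)$ belong to $\Gamma(u)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(b), $u_j$ eventually vanishes on each compact subset of the interior of $\{u=0\}$. This proves the second assertion. It also shows that $\sup_{B_r(p)}u\ge c_0r$ for $p\in\Gamma(u)$ and small $r$. Since $u$ is Lipschitz, $\{u>0\}$ has positive lower density at such points, and so $|\Gamma(u)|=0$.

It follows that $\chi_{\{u_j>0\}}\to\chi_{\{u>0\}}$ and $\D u_j\to\D u$ a.e., and hence $J(u_j,O)\to J(u,O)$ for $O\Subset\Omega$. Let $v$ be a competitor for $u$. Take a cutoff function $\zeta$, supported in a larger set $O$, that equals $1$ on the support of $v-u$. Then
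\[
J(u_j,O)\le J(\zeta v+(1-\zeta)u_j,O)\le J(v,O)+o(1).
\]
Letting $j\to\infty$ proves the minimality of $u$.
\end{proof}

\subsection{The singular set}
In the absence of a monotonicity formula, we locate flat balls by touching the free boundary from the zero set.

\begin{lemma}\label{lem:flatball}
Let $u$ be a minimizer in $B_1$ with $0\in\Gamma(u)$, and let $\sigma>0$. Then there are a unit vector $e$ and a ball $B_{2r}(p)\subset B_{1/4}$ such that $|u_{p,r}-(x\cdot e)^+|<\sigma$ in $\overline{B_2}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:basic}(c), $|\Gamma(u)|=0$ and $\{u=0\}\cap B_{1/8}$ has positive measure. So Lemma~\ref{lem:bony} applies to the closure of $\{u>0\}$ in $B_{1/8}$. It gives a Euclidean ball in $\{u=0\}$ that touches $\Gamma(u)$ at a non-characteristic point $p_0$.

Let $u_0$ be a limit of $u_{p_0,r}$ along a sequence $r\to0$. By Lemmas~\ref{lem:basic} and~\ref{lem:comp}, $u_0$ is a nonzero Lipschitz minimizer in $\G$. The rescaled Euclidean balls converge to a half-space $\{x\cdot e<0\}$. In the coordinates associated with $e$, we thus have $u_0=0$ for $t\le0$, and
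\[
a:=\sup_{t>0}\frac{u_0}{t}\in(0,\infty).
\]

Choose $(t_i,\xi_i)$ with $u_0(t_i,\xi_i)/t_i\to a$, and let $u_1$ be a subsequential limit of $(u_0)_{\xi_i,t_i}$. Then $u_1$ is a minimizer with $u_1\le at^+$ and $u_1(1,0)=a$. By Harnack's inequality applied to $at-u_1$, the set $\{t>0,\ u_1=at\}$ is open. It is also closed in $\{t>0\}$, so $u_1=at^+$. Lemma~\ref{lem:visc} with $\phi=at$ gives $a=1$.

By a diagonal argument, $t^+$ is a locally uniform limit of rescalings of $u$ whose centers tend to $p_0$ and whose radii tend to $0$.
\end{proof}

\begin{lemma}\label{lem:porous}
There is $\kappa=\kappa(\G)\in(0,1/2)$ with the following property. If $u$ is a minimizer in $B_{8r}(p)$ and $p\in\Gamma(u)$, then there is $p'\in\Gamma(u)\cap B_{r/2}(p)$ with $B_{\kappa r}(p')\cap\Sigma(u)=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that the statement fails for $\kappa=1/j$, with minimizers $u_j$ normalized so that $p=0$ and $r=1$. A subsequence converges in $B_1$ to a minimizer $u$ with $0\in\Gamma(u)$. Lemma~\ref{lem:flatball} with $\sigma=c_0\e_0$ gives $e$ and a ball $B_{2\varrho}(g)\subset B_{1/4}$ such that, for large $j$,
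\[
|(u_j)_{g,\varrho}-(x\cdot e)^+|<c_0\e_0\quad\text{in }\overline{B_2}.
\]
By Lemma~\ref{lem:basic}(b), $(u_j)_{g,\varrho}$ vanishes in $B_1\cap\{x\cdot e\le-\e_0\}$. It is therefore $\e_0$-close to $x\cdot e$ in $B_1$.

Theorem~\ref{thm:flat} gives $\Sigma(u_j)\cap B_{\varrho/2}(g)=\emptyset$. Moreover, the horizontal line through $g$ in the direction $e$ meets $\Gamma(u_j)$ within distance $\e_0\varrho$ of $g$. So the statement holds for $u_j$ with $\kappa=\varrho/4$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:min}]
The Lipschitz continuity follows from Lemma~\ref{lem:basic}(a). By Lemma~\ref{lem:basic}(c), $\mu$ is locally comparable to the restriction of $\mathcal H^{Q-1}$ to $\Gamma(u)$. Density of the regular points follows from Lemma~\ref{lem:porous}. For the dimension bound we use the standard argument for porous sets.

Let $S\subset\Sigma(u)$ be compact, and let $U_r$ be its open $r$-neighborhood. For small $r$, take a maximal $2r$-separated set $p_1,\dots,p_N$ in $S$. The balls $B_r(p_i)$ are disjoint, and the balls $B_{3r}(p_i)$ cover $U_r$. Hence
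\[
cNr^{Q-1}\le\mu(U_r)\le CNr^{Q-1}.
\]
By Lemma~\ref{lem:porous}, each $B_r(p_i)$ contains a ball of radius $\kappa r/2$ that is centered on $\Gamma(u)$ and does not meet $U_{\kappa r/2}$. Thus
\[
\mu(U_r\setminus U_{\kappa r/2})\ge cNr^{Q-1}\ge c'\mu(U_r),
\]
with $c'=c'(\G)>0$. Iteration gives $\mu(U_r)\le C_Sr^{\e_1}$ for some $\e_1=\e_1(\G)>0$. Therefore $N\le C_Sr^{-(Q-1-\e_1)}$, and $\dim_{\mathcal H}S\le Q-1-\e_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ex}]
Let $N$ be the Kor\'anyi gauge of the first Heisenberg group, so that $N^{-2}$ is harmonic away from $0$. Minimize $J$ in $\{1<N<R\}$ with boundary values $M$ on $\{N=1\}$ and $0$ on $\{N=R\}$. Since
\[
J(\min\{u,v\})+J(\max\{u,v\})=J(u)+J(v),
\]
the minimum of two minimizers is a minimizer. Hence there is exactly one minimizer $u$ with least integral. It is invariant under rotations about the vertical axis.

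Let $p$ be a point of the axis with $N(p)=2$, and let $R>3$. The harmonic replacement $h$ of $u$ in $\{1<N<3\}$ satisfies $h\ge M(N^{-2}-1/9)$. As in \eqref{eq:repl}, $\|h-u\|_{L^2}\le C$. If $u(p)=0$, Lemma~\ref{lem:basic}(a) gives $u\le C$ in a fixed ball around $p$. For large $M$, independent of $R$, these three bounds are incompatible. We fix such an $M$, so that $u(p)>0$.

Since $u$ is subharmonic, $u\le MN^{-2}$. By Lemma~\ref{lem:basic}(b), $u$ vanishes on $\{N=R/2\}$ when $R$ is large. Hence the axis contains a free boundary point $p_0$. If $p_0$ were regular, then $\D u(p_0)$, taken from the positive side, would be a unit vector by Lemma~\ref{lem:visc} and would be fixed by all rotations of $\R^2$. This is impossible, so $p_0\in\Sigma(u)$.
\end{proof}

\end{document}
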